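\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\tb}{\mathrm{tb}}
\newcommand{\TB}{\overline{\mathrm{tb}}}
\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\lk}{\mathrm{lk}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\Dh}{\widehat{D}}

\begin{document}

\title[Contractible manifolds without tight contact structures]{Legendrian Whitehead doubles and contractible 3--manifolds without tight contact structures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Tight contact structures, Open 3--manifolds, Legendrian knots, Whitehead doubles}

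\begin{abstract}
We construct uncountably many contractible open 3--manifolds that carry no tight contact structure of either orientation. Each is an increasing union of solid tori, so all of its compact submanifolds carry tight structures. For twisted Whitehead manifolds we give a numerical criterion for the existence of a tight structure, which is sharp up to a universal constant. The obstruction comes from a theorem about Legendrian satellites. In any tight contact 3--manifold, and for any null-homologous knot $K$, we compute the maximal Thurston--Bennequin invariant of every twisted Whitehead double of $K$, up to a universally bounded error, in terms of that of $K$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{El3} Eliashberg proved that $\R^3$ carries exactly one tight contact structure up to isotopy. Other open 3--manifolds carry many. There are uncountably many on $S^1\times\R^2$ \cite{El1}, and Tripp \cite{Tr} proved the same for the interior of any compact, orientable, irreducible 3--manifold with a boundary component of positive genus. The purpose of this paper is to show that an open 3--manifold which is not the interior of a compact one may carry no tight contact structure at all, even when it is contractible.

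Irreducible 3--manifolds without tight contact structures are scarce. The first was found by Etnyre and Honda \cite{EH1}. Lisca and Stipsicz \cite{LS} showed that the closed Seifert fibered examples are exactly the $(2n-1)$--surgeries on the torus knots $T_{2,2n+1}$, and all of these do carry tight structures after reversing orientation. No other closed irreducible example has been found; see the account of Li, Wan and Zhou \cite{LWZ}. Compact, orientable, irreducible manifolds with non-empty boundary always carry tight structures \cite{HKM1}. To our knowledge, the manifolds below are the first irreducible examples outside the list of Lisca and Stipsicz, and the first irreducible examples that fail for both orientations.

Our starting point is the work of Etnyre, Vela-Vick and Zarev \cite{EVZ}. They attach an infinite sequence of contact layers to a knot complement, extract invariants from the resulting direct limit, and propose to study other noncompact 3--manifolds in the same spirit. We examine what happens when the layers are Whitehead link exteriors instead of thickened tori. It turns out that a deficit in twisting is doubled each time it passes inward through a layer, and infinitely many doublings can leave no room for a tight structure.

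The rest of the introduction states the results. Contact structures are positive unless we say otherwise.

\subsection{Twisted Whitehead Manifolds}

Let $V=S^1\times D^2$, let $\lambda=S^1\times\{pt\}$, and let $P\subset V$ be the untwisted Whitehead pattern, with a positive or a negative clasp. Let $K$ be a null-homologous knot in an oriented 3--manifold. Identify $V$ with a tubular neighborhood of $K$ so that $\lambda$ has framing $t$ relative to the Seifert framing. The image of $P$ is the \emph{$t$--twisted Whitehead double} $\Wh_t(K)$.

Now let $\bt=(t_1,t_2,\dots)$ be a sequence of integers. Form a nested sequence of solid tori
\[
V_0\subset V_1\subset V_2\subset\cdots
\]
with cores $K_i$, in which $V_{i-1}$ is a tubular neighborhood of a copy of $P$ in $V_i$. Then $K_i$ is null-homologous in $V_{i+1}$, and we choose the inclusions so that
\[
K_{i-1}=\Wh_{t_i}(K_i).
\]
We call the union $W(\bt)$ a \emph{twisted Whitehead manifold}. Unless we say otherwise, its clasps are positive. Each $V_{i-1}$ is null-homotopic in $V_i$, so $W(\bt)$ is contractible. The zero sequence gives the manifold of Whitehead \cite{Wh}, and towers of this kind were studied by McMillan \cite{Mc} and by Kister and McMillan \cite{KM}.

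\begin{theorem}\label{thm:main}
There are uncountably many pairwise non-diffeomorphic contractible open 3--manifolds that admit no tight contact structure, positive or negative. One of them is $W(\bt)$ with $t_i=(-1)^i\,i$.
\end{theorem}

Every compact subset of $W(\bt)$ lies in a solid torus, and so embeds in the standard contact 3--sphere. The obstruction therefore cannot be seen on any one compact piece. It is measured by the weighted sums
\[
s_N(\bt)=t_N+\tfrac12t_{N-1}+\tfrac14t_{N-2}+\dots+\tfrac1{2^{N-1}}t_1 .
\]

\begin{theorem}\label{thm:criterion}
There is a constant $C_0$ such that the following hold for every sequence $\bt$ and either choice of clasp.
\begin{enumerate}
\item If $\limsup_N s_N(\bt)>C_0$, then $W(\bt)$ admits no tight contact structure.
\item If $\limsup_N s_N(\bt)<-C_0$, then $W(\bt)$ admits a tight contact structure.
\end{enumerate}
\end{theorem}

\begin{remark}
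Suppose an open contact manifold is exhausted by compact submanifolds with convex boundary. The gluing maps of \cite{HKM2} assemble their contact classes into an element of a direct limit of sutured Floer homology groups, as in \cite{EVZ}. On the manifolds of Theorem~\ref{thm:main} this element vanishes for every contact structure, since some member of the exhaustion is overtwisted. Our proofs do not use Floer homology.
\end{remark}

\subsection{Legendrian Whitehead Doubles}

For a null-homologous knot $K$ in a tight contact manifold, write $\TB(K)$ for the maximal Thurston--Bennequin invariant of its Legendrian representatives. Theorem~\ref{thm:criterion} rests on the following result.

\begin{theorem}\label{thm:double}
There is a constant $C$ with the following property. Let $(M,\xi)$ be any tight contact 3--manifold, compact or not, let $K\subset M$ be a null-homologous knot, and let $t$ be an integer. Then, for either choice of clasp,
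\[
\bigl|\,\TB(\Wh_t(K))-2\min\{0,\,\TB(K)-t\}\,\bigr|\le C .
\]
\end{theorem}

The lower bound on $\TB(\Wh_t(K))$ comes from the usual Legendrian satellite construction. The upper bound is the new part. Since a double has genus at most one, the Bennequin inequality gives only $\tb\le1$.

Legendrian doubles of the unknot in the standard sphere were classified by Etnyre, Ng and V\'ertesi \cite{ENV}. Etnyre and V\'ertesi \cite{EV} studied Legendrian doubles of other knots under a uniform thickness hypothesis, which allows one to work inside a standard neighborhood of a Legendrian companion. That hypothesis already fails for positive torus knots \cite{ELT}. In $W(\bt)$ we know nothing in advance about the contact structures on the solid tori $V_i$, which may be virtually overtwisted. We therefore do not use the companion torus. Instead we read off a Legendrian copy of $K$ from the dividing set on a clasp disk.

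The analysis of the clasp is related to that in \cite{ENV}. The idea of maximizing the twisting along a Legendrian skeleton, and then counting dividing arcs up to bounded error, is taken from Colin, Giroux and Honda \cite{CGH}.

\subsection{Supplementary Results and Questions}

In Section~\ref{sec:examples} we show that the classical Whitehead manifold carries a tight contact structure that does not embed in the standard sphere. We also show that every orientable open 3--manifold is homotopy equivalent to one with no tight contact structure.

We have not computed the constants $C$ and $C_0$, so Theorem~\ref{thm:criterion} leaves a bounded range of values undecided.

\begin{question}
For exactly which sequences $\bt$ does $W(\bt)$ admit a tight contact structure?
\end{question}

Our argument needs infinitely many layers, and it does not settle the existence problem for closed hyperbolic 3--manifolds. It does suggest an intermediate problem.

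\begin{question}
Does every orientable complete hyperbolic 3--manifold with infinitely generated fundamental group admit a tight contact structure?
\end{question}

\subsection*{Organization}
Part~\ref{part1} proves Theorem~\ref{thm:double}. Section~\ref{sec:back} collects the facts we need about convex surfaces. Section~\ref{sec:clasp} introduces Legendrian clasps, and Section~\ref{sec:dividing} studies the dividing set on the disk associated to a minimal one. In Part~\ref{part2}, Section~\ref{sec:open} proves Theorems~\ref{thm:criterion} and~\ref{thm:main}, and Section~\ref{sec:examples} contains examples.

\part{The Thurston--Bennequin invariant of a Whitehead double}\label{part1}

\section{Background}\label{sec:back}

We refer to \cite{Gi,Ho,EH2} for the theory of convex surfaces and Legendrian knots, and state here the results that will be used.

\subsection{Twisting and Bounded Errors}

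Throughout, $O(1)$ denotes a quantity whose absolute value is bounded by a universal constant. The constant may depend on finitely many local models chosen below. It does not depend on $M$, $\xi$, $K$, $t$ or the Legendrian knot under consideration.

Let $\gamma$ be a Legendrian arc or closed curve on a surface $\Sigma$. We write $\omega(\gamma)$ for the angle through which $\xi$ turns relative to $\Sigma$ along $\gamma$, measured in \emph{left-handed half twists}. Thus the contact framing of a closed curve is the surface framing minus $\omega(\gamma)/2$.

For a piecewise Legendrian curve we add the contributions of the pieces. At a corner where both pieces lie on $\Sigma$, the surface is tangent to $\xi$. Such a corner can be rounded in a small Darboux ball, and doing so changes $\omega$ by $O(1)$.

\subsection{Convex Surfaces and Bypasses}

\begin{theorem}[Giroux 1991, Honda 2000, \cite{Gi,Ho}]\label{thm:convex}
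Let $\Sigma$ be a compact oriented surface in $(M,\xi)$. Assume that each boundary component is Legendrian and has $\omega>0$.
\begin{enumerate}
\item After a $C^0$--small isotopy fixing its boundary, $\Sigma$ is convex. A boundary component $b$ then contains exactly $\omega(b)$ endpoints of the dividing set $\Gamma_\Sigma$. These alternate with the points of $b$ at which $\Sigma$ is tangent to $\xi$.
\item (Legendrian realization.) Suppose $\Sigma$ is convex. Let $\gamma\subset\Sigma$ be transverse to $\Gamma_\Sigma$, and be either a simple closed curve or a properly embedded arc ending at points where $\Sigma$ is tangent to $\xi$. Assume that every component of $\Sigma\setminus(\Gamma_\Sigma\cup\gamma)$ has a point of $\Gamma_\Sigma$ in its closure. Then $\gamma$ can be made Legendrian by an isotopy of $\Sigma$ through convex surfaces which fixes $\partial\Sigma$ and stays in any given neighborhood of $\Sigma$. One then has $\omega(\gamma)=\#(\gamma\cap\Gamma_\Sigma)$ for a closed curve, and $\omega(\gamma)=\#(\gamma\cap\Gamma_\Sigma)+O(1)$ for an arc.
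\item If $\xi$ is tight and $\Sigma$ is convex and is not a sphere, then no component of $\Gamma_\Sigma$ bounds a disk in $\Sigma$.
\end{enumerate}
\end{theorem}

The next statement is the usual destabilization along a bypass.

\begin{lemma}[Honda 2000, Etnyre--Honda 2001, \cite{Ho,EH2}]\label{lem:bypass}
Let $a$ be a Legendrian arc in the boundary of a convex surface $\Sigma$. Suppose a dividing arc joins two consecutive endpoints of $\Gamma_\Sigma$ on $a$ and cuts off a half-disk, and that $a$ contains further endpoints on both sides of this pair. Then $a$ is isotopic, rel a neighborhood of its ends and within a neighborhood of $a$ and the half-disk, to a Legendrian arc with two fewer left-handed half twists.
\end{lemma}

\subsection{Legendrian Knots and Graphs}

\begin{theorem}[Eliashberg 1992, \cite{El2}]\label{thm:bennequin}
If a Legendrian knot $L$ in a tight contact 3--manifold bounds an embedded orientable surface of genus $g$, then $\tb(L)\le 2g-1$.
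\end{theorem}

In particular $\TB(K)$ is finite and is attained.

A Legendrian graph has a \emph{ribbon}, which is a compact surface that retracts onto the graph and is tangent to $\xi$ along it. Rounding the corners of a cycle in the graph gives a Legendrian knot whose contact framing is the framing given by the ribbon.

The graph also has arbitrarily thin \emph{standard neighborhoods} with convex boundary. Such a neighborhood consists of a Darboux ball around each vertex and a contact 1--handle $D^2\times I$ around each edge. The radial vector field on a 1--handle is a contact vector field. The dividing set on $\partial D^2\times I$ consists of two arcs, and the radius from any point of these arcs to the core is Legendrian.

\section{Legendrian Clasps}\label{sec:clasp}

\subsection{The Geometric Setup}

The pattern $P$ bounds a \emph{clasp disk} $f_0\colon D\to V$. This is a thin band that runs once around $V$, with its two ends pushed through each other. It has a single arc $e_0$ of transverse double points, whose endpoints $p$ and $q$ lie on $P$.

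The preimage of $e_0$ consists of two disjoint arcs $\sigma_1,\sigma_2\subset D$, which we call the \emph{slits}. Each slit runs from a \emph{base} on $\partial D$ to a \emph{tip} in the interior. The base of $\sigma_1$ and the tip of $\sigma_2$ map to $p$. The base of $\sigma_2$ and the tip of $\sigma_1$ map to $q$. We use two properties of this picture.
\begin{enumerate}
\item[(D1)] The map $f_0$ is injective on $D\setminus\sigma_1$ and on $D\setminus\sigma_2$. The preimage of $P$ consists of $\partial D$ and the two tips, and $P$ is transverse to the disk at each tip.
\item[(D2)] Let $\gamma\subset D$ be an embedded arc from $\sigma_1$ to $\sigma_2$ which is otherwise disjoint from the slits. Then $f_0(\gamma)$, closed up along $e_0$, is isotopic to the core of $V$.
\end{enumerate}
For (D2), note that all such arcs are isotopic, and that the claim is clear for an arc of $\partial D$ joining the two bases.

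A \emph{spoke} for $\sigma_1$ is an embedded arc $\gamma\subset D\setminus\sigma_2$ from the tip of $\sigma_1$ to $\partial D$. Spokes for $\sigma_2$ are defined symmetrically. By (D1), $f_0(\gamma)$ is an embedded arc meeting $P$ exactly in its endpoints.

Let $\beta(\gamma)$ be the band attached to $P$, with core $f_0(\gamma)$, that is tangent to the disk except for a quarter turn near the tip. We choose the direction of the quarter turn so that surgery along the band splits $P$ into two components. Set $\beta_0=\beta(\sigma_1)$.

Any two spokes for $\sigma_1$ are isotopic through spokes, so $P\cup\beta(\gamma)$ is isotopic to $P\cup\beta_0$ for each of them. The same holds for spokes for $\sigma_2$ after a fixed number of twists is added to the band, because $\beta(\sigma_1)$ and $\beta(\sigma_2)$ have the same core.

\subsection{The Twisting of a Clasp}

For the rest of Part~\ref{part1}, fix a tight contact manifold $(M,\xi)$, a null-homologous knot $K$, an integer $t$, and a Legendrian representative $L$ of $\Wh_t(K)$. Call an embedding $j\colon V\to M$ \emph{admissible} if $j(P)=L$ and $j$ is isotopic to the embedding that defines $\Wh_t(K)$. We write $f=j\circ f_0$ and $e=j(e_0)$, and keep the names $p$ and $q$ for the ends of $e$.

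\begin{definition}
A \emph{Legendrian clasp} for $L$ is an admissible embedding $j$ for which $e$ is Legendrian. The band $j(\beta_0)$ is then tangent to $\xi$ at $p$ and $q$. We let $\nu(j)$ be the number of left-handed half twists that $\xi$ makes relative to this band along $e$.
\end{definition}

Legendrian clasps exist, since any arc can be approximated by a Legendrian arc. The next lemma is how we will produce new ones.

\begin{lemma}\label{lem:exchange}
Let $j$ be admissible, and let $\gamma$ be a spoke such that $f(\gamma)$ is piecewise Legendrian with at most eight corners. Then $L$ has a Legendrian clasp $j'$ with $\nu(j')\le\omega(f(\gamma))+O(1)$, where $\omega$ is measured relative to the clasp disk.
\end{lemma}

\begin{proof}
Round the corners of $f(\gamma)$. Along the resulting Legendrian arc, $\xi$ makes $\omega(f(\gamma))+O(1)$ left-handed half twists relative to $j(\beta(\gamma))$. There is an ambient isotopy of $V$ which returns $P$ to itself and carries $\beta_0$ to $\beta(\gamma)$, up to a bounded number of twists. Composing $j$ with this isotopy, and with the isotopy that rounds the corners, gives $j'$.
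\end{proof}

\begin{lemma}\label{lem:tb}
Every Legendrian clasp $j$ for $L$ satisfies
\[
\tb(L)\le 2\bigl(\TB(K)-t\bigr)+\nu(j)+O(1).
\]
\end{lemma}

\begin{proof}
If $\nu=\nu(j)$ is odd, modify $e$ near $p$ by a fixed local model so that it leaves $L$ on the other side. This changes $\nu$ by a bounded odd number. We may therefore assume that $\nu$ is even.

The band $\beta_\xi$ along $e$ that is tangent to $\xi$ then differs from $j(\beta_0)$ by $\nu/2$ left-handed full twists. So surgery along $\beta_\xi$ splits $L$ into two components, and the ribbon of the graph $L\cup e$ is a pair of pants. Its boundary components are parallel to $L$ and to the two cycles $c_1,c_2$ that contain $e$. Both cycles have the knot type of $K$, by (D2).

Orient the cycles so that $[L]=[c_1]+[c_2]$ in the ribbon, and let $c_1',c_2'$ be the corresponding boundary components. Evaluating the Seifert form of the ribbon on $[L]$ gives
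\[
\tb(L)=\tb(c_1)+\tb(c_2)+2\lk(c_1',c_2').
\]
Surgery on $P$ along $\beta_0$ yields a fixed link consisting of two oppositely oriented cores of $V$. The image of this link under $j$ has linking number $-t+O(1)$. The two edges of the band are oppositely oriented, so each left-handed full twist raises the linking number by one. Hence $\lk(c_1',c_2')=-t+\nu/2+O(1)$. The lemma follows from $\tb(c_i)\le\TB(K)$.
\end{proof}

Lemma~\ref{lem:tb} bounds the integer $\nu$ from below. We call a Legendrian clasp for $L$ \emph{minimal} if it attains the least value of $\nu$.

\section{Dividing Sets on the Clasp Disk}\label{sec:dividing}

If a minimal clasp has bounded $\nu$, then Lemma~\ref{lem:tb} already gives the inequality we want. This section deals with the remaining case.

\begin{proposition}\label{prop:core}
There is a universal constant $C_1$ such that, if a minimal clasp for $L$ has $\nu>C_1$, then $\TB(K)\ge t-C_1$.
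\end{proposition}

\subsection{A Normal Form}

Let $j$ be a minimal clasp, and assume that $\nu=\nu(j)$ is large and positive. After a small Legendrian isotopy of $e$, the graph $\Theta=L\cup e$ agrees near each vertex with a fixed Darboux model. Let $H$ be a thin standard neighborhood of $\Theta$. An isotopy of $j$ that preserves $\Theta$ does not change $\nu$, and we use one to arrange the following.
\begin{enumerate}
\item[(N1)] In the balls of $H$ around $p$ and $q$, the clasp disk is one of finitely many fixed configurations.
\item[(N2)] The 1--handle around $e$ is $\{x^2+y^2\le1\}\times[0,n]$, where $n=\nu+O(1)$, and on it
\[
\xi=\ker\bigl(\cos(\pi z)\,dx-\sin(\pi z)\,dy\bigr).
\]
The arc $e$ is the axis, and the \emph{height} $z$ increases from $p$ to $q$. The sheets of the clasp disk through $\sigma_1$ and $\sigma_2$ are $\{x=0\}$ and $\{y=0\}$.
\item[(N3)] In each of the two 1--handles around arcs of $L$, the clasp disk is a union of radii.
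\end{enumerate}
Condition (N1) can be met because an orientation-preserving germ of a diffeomorphism that preserves an oriented line, and a ray transverse to it, is isotopic to the identity through such germs. Once the vertices are standard, the clasp disk is determined near each edge by a framing. For the edge $e$, we choose $n$ so that the model in (N2) has this framing, up to a bounded amount of twisting that we push into the balls.

Let $\Dh$ be the closure of $f(D)\setminus H$. It is an embedded disk with boundary on $\partial H$. We make $\partial\Dh$ Legendrian on $\partial H$ and transverse to $\Gamma_{\partial H}$; in the handle around $e$ this is already the case. Then we make $\Dh$ convex, keeping its boundary fixed. Passing through the 1--handles, $\partial\Dh$ traverses six arcs in the cyclic order
\[
B_1,\ E_1,\ E_2,\ B_2,\ E_3,\ E_4 .
\]
These are separated by arcs lying in the two balls. The arcs $B_1$ and $B_2$ run parallel to $L$. The arcs $E_1$ and $E_2$ are the vertical segments on the two sides of $\sigma_1$, and $E_3$ and $E_4$ are those on the two sides of $\sigma_2$. The end of $E_1$ adjacent to $B_1$ has height $0$. The end of $E_4$ adjacent to $B_1$ has height $n$. This reversal will be used in the proof of Proposition~\ref{prop:core}.

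Call the points of $\partial\Dh\cap\Gamma_{\partial H}$ \emph{nodes}. They are the points of $\partial\Dh$ at which $\Dh$ is tangent to $\xi$, so they alternate with the endpoints of $\Gamma_{\Dh}$. The nodes on $E_1$ and $E_2$ occur at integer heights, and those on $E_3$ and $E_4$ at half-integer heights. Each node in a 1--handle is joined to $\Theta$ by a Legendrian radius that lies in the clasp disk and has $\omega=O(1)$.

Call an arc of $\Gamma_{\Dh}$ \emph{ordinary} if each of its endpoints lies on one of the six arcs above, with at least two nodes of that arc on either side of it. By (N1), all but $O(1)$ of the dividing arcs are ordinary.

Suppose the endpoints of an ordinary arc lie on two different ones among the six arcs. Then there is a parallel arc $\delta\subset\Dh$, disjoint from $\Gamma_{\Dh}$, that ends at nodes adjacent to those endpoints. By Theorem~\ref{thm:convex}(2) we can make $\delta$ Legendrian, with $\omega(\delta)=O(1)$. We call $\delta$ the \emph{push-off} of the dividing arc. We will only realize one push-off at a time.

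\subsection{Minimal Clasps}

Say that a dividing arc \emph{crosses} $\Dh$ if it joins $E_1\cup E_2$ to $E_3\cup E_4$.

\begin{lemma}\label{lem:cross}
There is a universal constant $c_0$ such that the following holds for a minimal clasp. If an ordinary dividing arc has an endpoint on some $E_i$ at a height in $[c_0,n-c_0]$, then it crosses $\Dh$.
\end{lemma}

\begin{proof}
The two slits play symmetric roles, once $z$ is replaced by $n-z$. So we may assume that the given endpoint is on $E_1$ or $E_2$. There are three ways in which the arc can fail to cross. In each case we construct a clasp with smaller $\nu$.

\smallskip
\emph{Case 1: both endpoints lie on the same $E_i$.} The arc cuts off a half-disk, inside which we choose an innermost dividing arc. The vertical strip between $E_i$ and $e$ is convex, with horizontal dividing arcs. Adding this strip to $\Dh$ gives a convex surface with a segment of $e$ in its boundary, and Lemma~\ref{lem:bypass} applies to that segment. By (D1), the half-disk involved is disjoint from $L$ and from the rest of $e$. We obtain a Legendrian clasp with twisting $\nu-2$, contradicting minimality.

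\smallskip
\emph{Case 2: the other endpoint lies on $B_1$ or $B_2$.} Let $\delta$ be the push-off, and let $h\ge c_0-1$ be the height of its end on $E_1\cup E_2$. Consider the following path. Start at $q$ and follow $e$ down to height $h$. Then follow a radius to $\delta$, follow $\delta$, and follow a radius to $L$.

This path is the image of a spoke for $\sigma_1$, and it is piecewise Legendrian. Its first piece has $\omega=n-h+O(1)$ and the other three have $\omega=O(1)$. Lemma~\ref{lem:exchange} gives a clasp with twisting at most
\[
n-h+O(1)\le\nu-c_0+O(1).
\]
This contradicts minimality when $c_0$ is large.

\smallskip
\emph{Case 3: one endpoint lies on $E_1$ and the other on $E_2$.} Let $h\le h'$ be the heights of the ends of the push-off $\delta$. Then $h\le n-c_0+1$ and $h'\le n$. Say that the end at height $h$ is on $E_1$; the other possibility is symmetric.

Close $\delta$ up to a loop $\mu$ by following $E_2$ from height $h'$ down to height $h$, and then following the horizontal diameter of the handle back to $E_1$. This loop is piecewise Legendrian. It crosses $e$ once, at the point $u$ of height $h$. It bounds an embedded disk $f(\Delta)$, where $\Delta\subset D\setminus\sigma_2$ contains the tip of $\sigma_1$. The disk $f(\Delta)$ meets $L$ only at $q$, and transversely. After rounding the corners of $\mu$ we have
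\[
\omega(\mu)=h'-h+O(1).
\]
Also $\omega(\mu)>0$, by Theorem~\ref{thm:bennequin}.

Isotope $f(\Delta)$ near $q$ so that it contains a small standard meridional disk of $L$. This small disk is bounded by a Legendrian meridian $\mu_0$ with $\omega(\mu_0)=2$, and it contains a Legendrian radius from a point $u_0\in\mu_0$ to $L$. Let $A\subset f(\Delta)$ be the annulus between $\mu$ and $\mu_0$, and make $A$ convex.

The dividing set of $A$ has no closed components. Inessential ones are excluded by Theorem~\ref{thm:convex}(3). If there were an essential one, we could Legendrian realize a parallel copy of it. This would be an unknot with $\tb=0$, contradicting Theorem~\ref{thm:bennequin}. So $\Gamma_A$ consists of
\[
\tfrac12\bigl(\omega(\mu)+\omega(\mu_0)\bigr)=\tfrac12(h'-h)+O(1)
\]
arcs. There is an embedded arc in $A$ from $u$ to $u_0$ that crosses each of them at most once. It does not separate $A$, so it can be Legendrian realized, and it then has $\omega\le\frac12(h'-h)+O(1)$.

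Now follow $e$ from $p$ up to $u$, then follow this arc, and finally follow the radius from $u_0$ to $L$. All the perturbations above are induced by an ambient isotopy that fixes $L$ and the part of $e$ below $u$. So, for a perturbed admissible embedding, this path is the image of a spoke for $\sigma_1$. Lemma~\ref{lem:exchange} gives a clasp with twisting at most
\[
h+\tfrac12(h'-h)+O(1)\le\nu-\tfrac12c_0+O(1).
\]
This again contradicts minimality when $c_0$ is large.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:core}]
Fix $c_0$ as in Lemma~\ref{lem:cross}; from now on it is absorbed into $O(1)$. The endpoints of $\Gamma_{\Dh}$ on each $E_i$ occur at unit intervals of height. By Lemma~\ref{lem:cross}, all but $O(1)$ of them belong to ordinary arcs that cross $\Dh$.

The crossing arcs are disjoint, so they are linearly ordered, starting with the one closest to $B_1$. Consider the $m$th ordinary crossing arc, where $m=\lfloor n/2\rfloor$. If $\nu$ exceeds a universal constant, this arc exists and has its endpoints on $E_1$ and $E_4$. Moving away from $B_1$, the height on $E_1$ increases from $0$ and the height on $E_4$ decreases from $n$. So the two endpoints have heights
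\[
m+O(1)\qquad\text{and}\qquad n-m+O(1),
\]
and these differ by $O(1)$.

Let $\delta$ be the push-off of this arc. Extend $\delta$ by radii to $e$, and close it up by a segment of $e$, which has length $O(1)$. By (D2) the resulting piecewise Legendrian knot is isotopic to $K$.

Frame this knot by the clasp disk, making a quarter turn along the segment of $e$ in order to pass from one sheet to the other. All arcs in $\Dh$ from $E_1$ to $E_4$ are isotopic, so this framed knot is the image under $j$ of one of finitely many framed knots in $V$. Its framing is therefore $t+O(1)$. Relative to this framing, $\xi$ makes $O(1)$ half twists along each of the four pieces. Rounding the corners gives a Legendrian representative of $K$ with $\tb=t+O(1)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:double}}

The lower bound uses the standard satellite construction (see \cite{EV}). We record it in the form needed in Part~\ref{part2}.

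\begin{lemma}\label{lem:satellite}
There is a positive integer $c$ with the following property. Suppose $V$ is a standard neighborhood of a Legendrian core whose contact framing is $u$ relative to $\lambda$. Then $P$ has a Legendrian representative in $V$ with any prescribed value of $\tb$ that is at most $2\min\{0,u\}-c$.
\end{lemma}

\begin{proof}
By stabilizing the core we may assume $u\le0$. Identify $V$ with a neighborhood of the zero section of $J^1(S^1)$. Fix a front for the Whitehead pattern that is untwisted relative to the contact framing of the zero section, and that consists of two horizontal strands over some interval of $S^1$.

Insert $2|u|$ crossings between these strands. This adds $|u|$ right-handed full twists, so the new front represents $P$ relative to $\lambda$. The two strands are oppositely oriented, so $\tb$ drops by $2|u|$. Smaller values of $\tb$ are obtained by stabilizing.
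\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:double}]
Applying Lemma~\ref{lem:satellite} to a representative of $K$ with maximal $\tb$ gives
\[
\TB(\Wh_t(K))\ge2\min\{0,\TB(K)-t\}-c .
\]
For the reverse inequality, let $L$ be a Legendrian representative of $\Wh_t(K)$. It bounds a surface of genus one, so $\tb(L)\le1$. It remains to show that
\[
\tb(L)\le2\bigl(\TB(K)-t\bigr)+O(1).
\]
Choose a minimal clasp for $L$. If $\nu\le C_1$, this is Lemma~\ref{lem:tb}. If $\nu>C_1$, then $\TB(K)-t\ge-C_1$ by Proposition~\ref{prop:core}, and so
\[
\tb(L)\le1\le2\bigl(\TB(K)-t\bigr)+2C_1+1.\qedhere
\]
\end{proof}

\part{Contact structures on twisted Whitehead manifolds}\label{part2}

\section{Existence and Nonexistence}\label{sec:open}

Write $s_N=s_N(\bt)$, and note that $s_N=t_N+\frac12s_{N-1}$. Let $C$ and $c$ be the constants of Theorem~\ref{thm:double} and Lemma~\ref{lem:satellite}, and put $C_0=\max\{C+1,\,2c+2\}$.

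\subsection{Proof of Theorem~\ref{thm:criterion}}

\begin{proof}[Proof of (1)]
Suppose that $\xi$ is a tight contact structure on $W(\bt)$, and set $\tau_i=\TB(K_i)$. Each $\tau_i$ is an integer. Each $K_i$ bounds a surface of genus one, so $\tau_i\le1$. Theorem~\ref{thm:double} gives
\[
\tau_{i-1}\le2\tau_i-2t_i+C\qquad(i\ge1).
\]
Multiply the $i$th inequality by $2^{i-1}$ and sum over $1\le i\le N$. The result is
\[
\tau_0\le2^N\tau_N-2^Ns_N+(2^N-1)C .
\]
Hence $s_N\le1+C-2^{-N}\tau_0$ for every $N$, and $\limsup s_N\le C_0$.
\end{proof}

\begin{proof}[Proof of (2)]
Choose $i_0$ so that $s_i\le-2c-2$ for all $i\ge i_0$. For these $i$ define
\[
\tau_i=\lceil s_i\rceil+c+1 .
\]
Then $\tau_i\le-c$. For $i>i_0$ we also have
\[
2(\tau_i-t_i)-c\ \ge\ s_{i-1}+c+2\ >\ \tau_{i-1}.
\]
Together these give $\tau_{i-1}\le2\min\{0,\tau_i-t_i\}-c$.

Give $V_i$ the contact structure of a standard neighborhood of a Legendrian core whose contact framing is $\tau_i-t_i$ relative to $\lambda$. By Lemma~\ref{lem:satellite}, the pattern in $V_i$ has a Legendrian representative with $\tb=\tau_{i-1}$. So there is a contact embedding of $V_{i-1}$ onto a standard neighborhood of this representative.

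This embedding preserves contact framings. It therefore sends the longitude $\lambda$ of $V_{i-1}$ to the framing $t_{i-1}$, and so it is isotopic to the inclusion used to define $W(\bt)$. The union along these embeddings is thus diffeomorphic to $W(\bt)$. It is tight, because any disk lies in one of the tight solid tori $V_i$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

We first check that the construction produces many different manifolds.

\begin{lemma}\label{lem:distinct}
If there is a diffeomorphism $W(\bt)\to W(\bt')$ that takes $K_0$ to $K_0'$, then $|t_i|=|t_i'|$ for all $i$.
\end{lemma}

\begin{proof}
Let $T_i=\partial V_i$, and let $X_i$ be the closure of $V_i\setminus V_{i-1}$. Each $X_i$ is a Whitehead link exterior, so it is hyperbolic. Every incompressible torus in the exterior of $K_0$ lies in some $X_1\cup\dots\cup X_N$, and is therefore isotopic to exactly one $T_i$. It follows that, for any given $N$, the diffeomorphism can be isotoped to carry $X_i$ to $X_i'$ for all $i\le N$.

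Two slopes on $T_i$ are determined by these pieces. The Seifert longitude of $K_i$ is the only slope that is null-homologous in $X_{i+1}$. The slope $\lambda$ is the only one along which filling $X_i$ gives a solid torus. Indeed, Gabai \cite{Ga} showed that a knot in a solid torus with a non-trivial solid torus surgery is a $0$-- or $1$--bridge braid, whereas the Whitehead pattern has winding number zero and does not lie in a ball. The distance between these two slopes is $|t_i|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For a sequence $\epsilon=(\epsilon_i)$ of zeros and ones, set $t_i=(-1)^i(i+\epsilon_i)$. Summing the geometric series gives
\[
s_N(\bt)=(-1)^N\tfrac23N+O(1).
\]
So both $s_N(\bt)$ and $s_N(-\bt)$ are unbounded above. Reversing the orientation of $W(\bt)$ replaces $\bt$ by $-\bt$ and changes the sign of the clasps. By Theorem~\ref{thm:criterion}(1), neither orientation of $W(\bt)$ admits a tight contact structure.

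A 3--manifold contains only countably many isotopy classes of knots. By Lemma~\ref{lem:distinct}, it is therefore diffeomorphic to $W(\bt)$ for only countably many $\epsilon$. Since there are uncountably many choices of $\epsilon$, we obtain uncountably many diffeomorphism types.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Periodic towers}

The twisting need not be unbounded. If $t_i=(-1)^iT$, then $s_N$ accumulates at $\pm\frac23T$. So for $T>\frac32C_0$ this manifold has no tight contact structure of either orientation.

If instead $t_i=-T$ for all $i$, then $s_N\to-2T$. So for $T>\frac12C_0$ this manifold has a positive tight contact structure but no negative one.

\subsection{The Whitehead manifold}

The manifold $W(\mathbf 0)$ is an open subset of $S^3$, from which it inherits a tight contact structure. It also has a second one.

\begin{proposition}
The Whitehead manifold $W(\mathbf 0)$ carries a tight contact structure that does not embed in $(S^3,\xi_{std})$.
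\end{proposition}

\begin{proof}
The untwisted positive Whitehead pattern has a front in $J^1(S^1)$ with two positive crossings and two cusps. This front has $\tb=1$. Stabilize it once, and repeat the construction in the proof of Theorem~\ref{thm:criterion}(2) with every $\tau_i$ equal to $0$. This gives a tight contact structure on $W(\mathbf 0)$ in which every $K_i$ has a Legendrian representative with $\tb=1$.

Suppose that it embeds in $(S^3,\xi_{std})$. By Theorem~\ref{thm:bennequin}, every $K_i$ maps to a non-trivial knot. The tori $\partial V_i$ are then incompressible and pairwise non-parallel in the exterior of $K_0$ in $S^3$. This contradicts Haken finiteness.
\end{proof}

\subsection{Other homotopy types}

Tightness passes to open subsets, so our examples can be inserted into other manifolds.

\begin{corollary}
Every connected orientable open 3--manifold $M$ is homotopy equivalent to an orientable open 3--manifold $M'$ with no tight contact structure of either orientation. If $M$ is irreducible, then $M'$ may be taken to be irreducible.
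\end{corollary}

\begin{proof}
Let $W$ be a manifold from Theorem~\ref{thm:main}, and let $M'$ be an end sum of $M$ and $W$. Thus $M'$ is divided by a properly embedded plane into two open sets, diffeomorphic to $M$ and to $W$. Since $W$ is contractible, $M'$ is homotopy equivalent to $M$. If $M$ is irreducible then so is $M'$, by an innermost circle argument on the plane. A tight contact structure on $M'$ would restrict to one on $W$.
\end{proof}

\end{document}
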